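\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-Up}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Sec}{\operatorname{Sec}}
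\newcommand{\spn}[1]{\langle #1 \rangle}

\begin{document}

\title{Projective Manifolds of Subexponential Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setlength{\parskip}{.1in}

\section*{Introduction}

It is an old problem to describe the projective manifolds whose degree is small compared with their dimension. Two kinds of examples come to mind: complete intersections of small codimension, and varieties such as scrolls and quadric bundles that are fibred by these over a base of small dimension. The other familiar varieties, such as Grassmannians, Veronese varieties and abelian varieties, have degree at least exponential in the dimension. The aim of this paper is to prove that this reflects a general dichotomy. We show that a manifold of dimension $n$ and degree
\[ d \ \le \ 2^{n/5} \]
is generically fibred, over a base of dimension at most $\log_2 d$, by manifolds of codimension at most $\log_2 d$ in their linear spans.

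We begin with some history. Let $X \subseteq \PP^N$ be a smooth irreducible non-degenerate complex variety of dimension $n$ and degree $d \ge 2$. Barth and Van de Ven, and Hartshorne, showed that $X$ is a complete intersection when $n$ is large enough in terms of $d$ (see \cite{BV}, \cite{Hartshorne}). Bertram, Ein and Lazarsfeld \cite{BEL} proved that it suffices that $2d\cdot\codim X \le N$. By work of Gaffney and Lazarsfeld \cite{GL}, $X$ is algebraically simply connected if $d \le n$, and by Lazarsfeld's theorem on branched coverings \cite{LazBarth} it has the complex cohomology of projective space in degrees $\le n+1-d$. The closest precedent for our results is the theorem of Ionescu \cite{Ionescu}, who used adjunction theory to classify the manifolds with $d \le N$, apart from Fano manifolds with $b_2 = 1$. In each of these explicit statements the degree is bounded by a linear function of $n$ or of $N$. As far as we know, no general structure theorem was available even for $d \le n^2$.

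Throughout the paper we write
\[ c \ = \ \lfloor \log_2 d \rfloor . \]
Our main result is the following.

\begin{theoremalpha}\label{ThmA}
Let $X \subseteq \PP^N$ be a smooth variety of dimension $n$ and degree $d\ge 2$, and assume that $n \ge 5c$. Then there is a dense Zariski-open set $X^0 \subseteq X$, and a smooth proper surjective morphism
\[ \pi : X^0 \lra B^0 \]
with connected fibres, having the following property. If $b = \dim B^0$, and if $e$ is the codimension of any fibre in its linear span, then
\[ b + e \ \le \ \log_2 d \qquad \text{and} \qquad d \ \ge \ 2^e \binom{n-b-e+1}{b}. \]
\end{theoremalpha}

\noindent The base may be a point, in which case $X$ itself has codimension $\le \log_2 d$. The fibration is canonical: two points of $X^0$ lie on the same fibre exactly when their tangent spaces meet in dimension $\ge n-2c$. For comparison with the second inequality, the Segre product of $\PP^b$ with a complete intersection of $e$ quadrics has degree $2^e\binom{n}{b}$.

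For manifolds of Picard number one we obtain a sharp bound, under a slightly weaker hypothesis.

\begin{theoremalpha}\label{ThmB}
Let $X \subseteq \PP^N$ be a smooth non-degenerate variety of Picard number one, dimension $n$ and degree $d \ge 2$. If $n \ge 4c$ then
\[ \codim X \ \le \ \log_2 d, \]
with equality if and only if $X$ is a complete intersection of quadrics. Consequently, with no assumption on $n$,
\[ d \ \ge \ 2^{\,\min\{\codim X,\ \lfloor n/4\rfloor +1\}}. \]
\end{theoremalpha}

\noindent The quadratic Veronese embedding of $\PP^n$ has degree $2^n$ and codimension $\binom{n+1}{2}$. So the least degree of an $n$-fold of Picard number one and codimension $\ge n/2$ lies between $2^{n/4}$ and $2^n$, and the range of degrees in both theorems is optimal up to the constant in the exponent.

One deduces statements of Barth--Lefschetz type in which the degree enters only through its logarithm.

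\begin{corollaryalpha}\label{CorC}
Let $X \subseteq \PP^N$ be smooth and non-degenerate, of dimension $n$ and degree $d\ge 2$.
\begin{enumerate}
\item[(i).] If $X$ has Picard number one and $n \ge 4c$, then $X$ is simply connected, and $H^i(\PP^N,\ZZ) \lra H^i(X,\ZZ)$ is bijective for $i \le n-c$.
\item[(ii).] If $n \ge 5c$, then $H^0(X,\Omega^p_X) = 0$ for $c < p \le n-c$.
\end{enumerate}
\end{corollaryalpha}

Cones over rational normal curves show that smoothness is essential in Theorems \ref{ThmA} and \ref{ThmB}. However if the fibres are allowed to meet, then a similar picture holds for all varieties, and over any ground field of characteristic zero.

\begin{theoremalpha}\label{ThmD}
Let $K$ be a field of characteristic zero, and let $X \subseteq \PP^N_K$ be a geometrically irreducible variety of degree $d\ge 2$, with arbitrary singularities. Then there is a dominant rational map $\phi: X \dra B$, defined over $K$, such that $\dim B \le 6c$ and the general fibre of $\phi$ has codimension $\le 6c$ in its linear span.
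\end{theoremalpha}

Theorem \ref{ThmA} falls short of a full classification in two respects. Hartshorne's conjecture \cite{Hartshorne} predicts that the fibres of $\pi$ are complete intersections, and we do not prove this in general. Nor do we prove in general that $\pi$ extends to all of $X$. Both points are settled when $d$ is at most of order $n^2/\log n$ (Corollary \ref{Quadratic.Range}).

The proofs start in \S 1 from the remark that $X$ meets each of its tangent spaces in codimension at most $c$. This comes from a multiplicity count, of the sort used by Lazarsfeld to show that generic projections can have very long fibres (see \cite[\S 7.2]{PAG} and \cite{BE}). The main new observation appears in \S 2: when $n \ge 4c$, the relation ``$Z$ meets $Z'$'' is \emph{transitive} on the large components of these tangent sections. The resulting equivalence classes are the fibres of $\pi$. In \S 3 we bound their codimension by means of Zak's theorems \cite{Zak}, and prove Theorems \ref{ThmA} and \ref{ThmB}. Theorem \ref{ThmD} is proved in \S 4. It combines a theorem of Cohen and Moshkovitz \cite{CM} on ranks of tensors with a duality argument in the spirit of Landsberg's rank restrictions for second fundamental forms \cite{Landsberg}. Some questions are collected in \S 5.

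Except in \S 4 the ground field is $\mathbf{C}$. Varieties are reduced and irreducible. We write $\spn{Z}$ for the linear span of a set $Z \subseteq \PP^N$, and $\TT_xX \cong \PP^n$ for the embedded tangent space at a smooth point $x \in X$. The empty set has negative dimension.

\section{Tangent Sections and the Degree}

In this section we relate the degree of a variety to the size of its tangent sections, and we treat manifolds that are already known to have small codimension.

\begin{lemma}\label{Tangent.Lemma}
Let $X \subseteq \PP^N$ be a variety of dimension $n$ and degree $d$, and let $x \in X$ be any smooth point. Then
\[ \dim_x \big( X \cap \TT_xX \big) \ \ge \ n-c. \]
\end{lemma}

\begin{proof}
Write the dimension in question as $n-j$, and let $L \subseteq \TT_xX$ be a general $j$-plane through $x$. Then $x$ is an isolated point of $X \cap L$. Choose $n$ general linear forms $h_1,\ldots,h_n$ vanishing on $L$. They have only finitely many common zeroes on $X \smallsetminus L$, so $x$ is isolated among their common zeroes on $X$. By the refined B\'ezout theorem \cite[\S 12.2--12.3]{Fulton}, the intersection multiplicity at $x$ is at most $d$.

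On the other hand, the differentials at $x$ of the $h_i|_X$ vanish on the $j$-dimensional tangent space of $L$, so they span a space of dimension $\le n-j$. After a linear change of the $h_i$, at least $j$ of them therefore vanish on $X$ to order $\ge 2$ at $x$. The intersection multiplicity is at least the product of the orders of vanishing \cite[Corollary 12.4]{Fulton}. Thus $2^j \le d$.
\end{proof}

We will use two theorems of Zak \cite[Chapters I and II]{Zak}, for which one may also consult \cite[\S 3.4]{PAG}.

\begin{theorem}[Zak]\label{Zak.Thm}
Let $Y \subseteq \PP^{f+e}$ be a smooth non-degenerate variety of dimension $f$ and codimension $e$.
\begin{enumerate}
\item[(i).] The set of points at which a given hyperplane is tangent to $Y$ has dimension $\le e-1$.
\item[(ii).] If the secant variety $\Sec Y$ is not all of $\PP^{f+e}$, then $\dim \Sec Y \ge \tfrac{3}{2}f+1$.
\end{enumerate}
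\end{theorem}

The following consequence of (i) is also due to Zak. We recall the short proof.

\begin{lemma}\label{Span.Lemma}
With $Y$ as in Theorem \ref{Zak.Thm}, let $Z \subseteq Y$ be a subvariety with $2\dim Z \ge f+e$. Then $Z$ has codimension $\ge e$ in $\spn{Z}$.
\end{lemma}

\begin{proof}
Put $r = \dim Z$, and suppose that $\dim\spn{Z} < r+e$. The hyperplanes containing $Z$ then form a projective space of dimension $k \ge f-r$. At a smooth point $z$ of $Z$ they all contain $\TT_zZ$, so tangency to $Y$ at $z$ imposes at most $f-r$ linear conditions on them. The pairs $(z,H)$, with $H \supseteq Z$ tangent to $Y$ at $z\in Z$, therefore form a set of dimension $\ge r + k - (f-r)$. Hence some hyperplane is tangent to $Y$ along a set of dimension $\ge 2r-f \ge e$. This contradicts Theorem \ref{Zak.Thm} (i).
\end{proof}

These two lemmas already give the degree bound predicted by Hartshorne's conjecture, provided that the codimension is at most about $n/3$. The statement may well be familiar to experts. The point of Theorem \ref{ThmB} is that it makes no assumption on the codimension.

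\begin{proposition}\label{Small.Codim}
Let $Y \subseteq \PP^{f+e}$ be a smooth non-degenerate variety of dimension $f \ge 3e-1$ and codimension $e$. Then
\[ \deg Y \ \ge \ 2^e, \]
with equality if and only if $Y$ is a complete intersection of $e$ quadrics.
\end{proposition}

\begin{proof}
We may assume that $e \ge 1$. Fix $y \in Y$ and consider the scheme $W = Y \cap \TT_yY$. At a point where this intersection is not transverse, one of the hyperplanes containing $\TT_yY$ is tangent to $Y$. These hyperplanes form a $\PP^{e-1}$, so by Theorem \ref{Zak.Thm} (i) such points form a set of dimension $\le 2e-2 < f-e$. Every component of $W$ has dimension $\ge f-e$. It follows that $W$ is a generically reduced local complete intersection of pure dimension $f-e \ge 1$. In particular $W$ is reduced, and $\deg W = \deg Y$.

Near $y$, the scheme $W$ is defined in $\TT_yY$ by $e$ functions vanishing to order $\ge 2$. Therefore
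\[ \deg Y \ = \ \deg W \ \ge \ \operatorname{mult}_y W \ \ge \ 2^e . \]

Suppose that $\deg Y = 2^e$. Equality in the first inequality means that $W$ is a cone with vertex $y$. Equality in the second means that the initial forms of the $e$ functions are a regular sequence of quadrics, which then define the tangent cone of $W$ at $y$. So $W$ is a complete intersection of $e$ quadrics in $\TT_yY$.

It remains to lift these quadrics. Let
\[ W = Y_e \subseteq \ldots \subseteq Y_1 \subseteq Y_0 = Y \]
be the sections of $Y$ by a flag of linear spaces descending to $\TT_yY$, and let $\II_i$ be the ideal sheaf of $Y_i$ in the corresponding linear space. There are exact sequences
\[ 0 \lra \II_i(k-1) \lra \II_i(k) \lra \II_{i+1}(k) \lra 0 . \]
We have $H^1(\II_e(k)) = 0$ for all $k$. Moreover $H^1(\II_i(k)) = 0$ for $k \ll 0$, since $Y_i$ is Cohen--Macaulay of positive dimension. By descending induction on $i$ and ascending induction on $k$, all the groups $H^1(\II_i(k))$ vanish. Hence the equations of $W$ lift to $e$ quadrics containing $Y$. Their common zero-scheme meets $\TT_yY$ in dimension $f-e$, so it is a complete intersection of dimension $f$ and degree $2^e$. It therefore coincides with $Y$. The converse is clear.
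\end{proof}

\section{Construction of the Fibration}

In this section we construct the morphism $\pi$. Our hypotheses are as follows.

\begin{setup}\label{Setup}
$X \subseteq \PP^N$ is a smooth variety of dimension $n$ and degree $d \ge 2$, with $n \ge 4c$.
\end{setup}

\begin{definition}
A \emph{sheet} of $X$ is a closed subvariety $Z \subseteq X$ such that
\[ \dim Z \ \ge \ n-c \qquad \text{and} \qquad \dim \spn{Z} \ \le \ n . \]
\end{definition}

\noindent By Lemma \ref{Tangent.Lemma}, for every point $x \in X$ we can choose a sheet $Z_x$ with
\[ x \ \in \ Z_x \ \subseteq \ \TT_xX . \]

\begin{lemma}\label{Transitive}
Let $Z, Z', Z''$ be sheets. If $Z'$ meets both $Z$ and $Z''$, then $Z$ meets $Z''$.
\end{lemma}

\begin{proof}
Because $X$ is smooth, the non-empty sets $Z \cap Z'$ and $Z' \cap Z''$ have dimension $\ge n-2c$. Both lie in the projective space $\spn{Z'}$, whose dimension is at most $n \le 2(n-2c)$. Hence they intersect.
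\end{proof}

Write $x \sim y$ if some sheet through $x$ meets some sheet through $y$. By the Lemma the same is then true of any two sheets through these points, and $\sim$ is an equivalence relation on $X$. Each equivalence class is a union of sheets, any two of which meet. In particular the classes are connected.

\begin{lemma}\label{Closed}
One has $x \sim y$ if and only if $\dim (\TT_xX \cap \TT_yX) \ge n-2c$. In particular the graph $R \subseteq X \times X$ of the relation is Zariski-closed.
\end{lemma}

\begin{proof}
Put $P = \TT_xX \cap \TT_yX$. If $x \sim y$, then $Z_x \cap Z_y$ is a subset of $P$ of dimension $\ge n-2c$. Conversely, suppose that $\dim P \ge n-2c \ge 2c$. Since $Z_x$ has codimension $\le c$ in $\TT_xX$, the set $Z_x \cap P$ is non-empty of codimension $\le c$ in $P$. The same holds for $Z_y \cap P$, so these two sets meet.
\end{proof}

The existence of a quotient is now a simple case of the constructions of Campana and Koll\'ar--Miyaoka--Mori (see \cite[IV.4]{Kollar}). We give the argument in the form that we need.

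\begin{proposition}\label{Quotient}
In the situation of \ref{Setup}, there is a dense open set $X^0 \subseteq X$ and a smooth proper surjective morphism $\pi : X^0 \lra B^0$, each of whose fibres is a full equivalence class. The base $B^0$ is smooth, of dimension $b \le c$.
\end{proposition}

\begin{proof}
Give $R$ its reduced structure. Over a dense open set $X^1 \subseteq X$ the first projection $R \lra X$ is flat with reduced fibres. Sending a point to its class therefore defines a morphism $h$ from $X^1$ to the Hilbert scheme of $X$. Let $B$ be the closure of its image, and let $B^0 \subseteq h(X^1)$ be a dense open subset of $B$. The points $t \in B^0$ correspond to equivalence classes $C_t$, which are pairwise disjoint.

Let $\Gamma \subseteq X \times B$ be the closure of the graph of $h$, with projections
\[ u : \Gamma \lra X, \qquad q : \Gamma \lra B . \]
Since $\Gamma$ lies in the universal family, we have $z \in C_t$ whenever $(z,t) \in \Gamma$ and $t \in B^0$. For such a point, the fibre $u^{-1}(z)$ meets the open set $q^{-1}(B^0)$ only in $(z,t)$. But $u$ is proper and birational and $X$ is smooth, so this fibre is connected. It therefore consists of $(z,t)$ alone. By Zariski's main theorem, $u$ maps $q^{-1}(B^0)$ isomorphically onto an open set $X^0 \subseteq X$, and $q$ induces a proper surjection $\pi : X^0 \lra B^0$.

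The disjointness of the $C_t$ gives $\pi^{-1}(t) = C_t \cap X^0$. This set is open in $C_t$, and it is also closed since it is complete. As $C_t$ is connected, $\pi^{-1}(t) = C_t$. After shrinking $B^0$ we may assume that $B^0$ and $\pi$ are smooth. Finally, each class contains a sheet, so $b \le c$.
\end{proof}

\section{Codimension and Degree of the Fibres}

We now study the fibres of $\pi$, and prove Theorems \ref{ThmA} and \ref{ThmB}. Keeping the notation of the previous section, we assume in addition that
\begin{equation}\label{Hyp}
n \ \ge \ 4c + b .
\end{equation}
This holds if $n \ge 5c$, or if $b = 0$. Fix any fibre $F = \pi^{-1}(t)$. It is a smooth connected projective variety, of dimension $f = n-b \ge 4c$. Write
\[ \Lambda = \spn{F}, \qquad \dim \Lambda = f+e . \]
Note that $Z_x \subseteq F$ for every $x \in F$.

The plan is to bound $e$ crudely by means of secant varieties, and to deduce that $\Lambda$ cuts out $F$ cleanly at its general point. This forces the sheets $Z_x$ to lie in the tangent spaces of $F$, from which the sharp bound follows.

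\begin{lemma}\label{Crude}
One has $e \le 2c$.
\end{lemma}

\begin{proof}
Let $x,y \in F$. The sheets $Z_x$ and $Z_y$ meet, and they lie in the smooth variety $F$, so
\[ \dim (Z_x \cap Z_y) \ \ge \ 2(n-c)-f . \]
This set is contained in $\TT_xX \cap \TT_yX$, inside which $\TT_xF \cap \TT_yF$ is defined by $2b$ linear equations. Therefore
\[ \dim (\TT_xF \cap \TT_yF) \ \ge \ 2(n-c)-f-2b \ = \ f-2c . \]
By Terracini's lemma, $\Sec F$ has the same dimension as the span of two general tangent spaces of $F$. Hence $\dim \Sec F \le f+2c \le \tfrac32 f$. Theorem \ref{Zak.Thm} (ii) now shows that $\Sec F = \Lambda$, and the assertion follows.
\end{proof}

The normal bundle $N_{F/X}$ is trivial, with fibre $V = T_tB^0$. Let
\[ \Sigma \ \subseteq \ F \times \PP^{b-1} \]
be the closed set of pairs $(x,[v])$, with $0 \ne v \in V$, such that the normal direction at $x$ determined by $v$ is tangent to $\Lambda$. If $x \in F$ lies outside the image of $\Sigma$, then $\TT_xX \cap \Lambda = \TT_xF$.

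\begin{lemma}\label{Clean}
The set $\Sigma$ is empty or has dimension $\le e+b-2$.
\end{lemma}

\begin{proof}
View $N_{F/X}$ and $N_{F/\Lambda}$ as subbundles of $N_{F/\PP^N}$. Along the fibre $\Sigma_v \subseteq F$ of $\Sigma$ over $[v]$, the vector $v$ defines a nowhere vanishing section of the rank $e$ bundle $N_{F/\Lambda}$. If $e = 0$ this means that $\Sigma_v$ is empty. Otherwise, the self-intersection formula gives
\[ c_e(N_{F/\Lambda}) \ = \ \deg F \cdot H^e, \]
where $H$ is the hyperplane class. This class has positive degree on every $e$-dimensional subvariety of $F$, so $\dim \Sigma_v \le e-1$.
\end{proof}

\begin{proposition}\label{Sharp}
One has $b+e \le c$ and $\deg F \ge 2^e$.
\end{proposition}

\begin{proof}
By the two lemmas, $\dim \Sigma < 3c < f$. So there is a point $x \in F$ outside the image of $\Sigma$, and then
\[ Z_x \ \subseteq \ \TT_xX \cap \Lambda \ = \ \TT_xF . \]
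Thus $Z_x$ has codimension at most $f-(n-c) = c-b$ in its span. On the other hand
\[ 2 \dim Z_x \ \ge \ 2n-2c \ \ge \ n+2c \ \ge \ f+e, \]
so Lemma \ref{Span.Lemma} applies to $Z_x \subseteq F \subseteq \Lambda$. It shows that $e \le c-b$. In particular $f \ge 4e$, and the second statement follows from Proposition \ref{Small.Codim}.
\end{proof}

To compare the degrees of $X$ and $F$ we blow up the fibre. Similar blow-ups are used in \cite{BSS} to bound the Chern numbers of very ample vector bundles.

\begin{proposition}\label{Degree}
One has
\[ d \ \ge \ \binom{n-b-e+1}{b} \cdot \deg F . \]
\end{proposition}

\begin{proof}
We may assume that $b \ge 1$. Put $k = b+e-1$, and let $X' \lra X$ be the blow-up of $F$, with exceptional divisor $E = F \times \PP^{b-1}$. The hyperplanes containing $\Lambda$ determine a subseries of $|H-E|$ on $X'$, whose base locus is the union of $\Sigma \subseteq E$ and $(X \cap \Lambda) \smallsetminus F$.

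We claim that this base locus has dimension $\le k$. For $\Sigma$ this is Lemma \ref{Clean}. For the rest, observe that a closed subset of $\Lambda$ disjoint from $F$ has dimension $\le e-1$. This applies to $\Lambda \cap (X \smallsetminus X^0)$, and to the intersection of $\Lambda$ with each fibre of $\pi$ other than $F$. Hence $(X \cap \Lambda) \smallsetminus F$ has dimension $\le e-1+b$, as claimed.

On the intersection of $k$ general members of the free series $|H|$, our subseries thus has at most finitely many base points. So $H-E$ is nef there, and
\[ H^k \cdot (H-E)^{n-k} \ \ge \ 0 . \]
Since $N_{F/X}$ is trivial, one has $H^{n-j}\cdot E^j = 0$ for $j \ne 0,b$, while $H^{n-b}\cdot(-E)^b = -\deg F$. The intersection number above therefore equals $d - \binom{n-k}{b}\deg F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Take $\pi$ as in Proposition \ref{Quotient}. Since $b \le c$ and $n \ge 5c$, the inequality \eqref{Hyp} holds. Now apply Propositions \ref{Sharp} and \ref{Degree}.
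\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Assume that $n \ge 4c$, and take $\pi$ as in Proposition \ref{Quotient}. Suppose that $b \ge 1$. The closure of the preimage of a prime divisor of $B^0$ is then a non-zero effective divisor on $X$ which is disjoint from a general fibre. The fibres are complete and of positive dimension, so this divisor is not ample. That is impossible when the Picard number is one.

Hence $b = 0$ and $F = X$, and \eqref{Hyp} holds. Proposition \ref{Sharp} gives $\codim X \le c$, and Proposition \ref{Small.Codim} identifies the case of equality. For the last assertion, note that if $n < 4c$ then $c \ge \lfloor n/4 \rfloor +1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
The theorem of Barth and Larsen \cite[\S 3.2]{PAG} states that a smooth variety of dimension $f$ and codimension $e$ in projective space has the same integral cohomology as the ambient space in degrees $\le f-e$, and is simply connected if $f > e$. So (i) follows from Theorem \ref{ThmB}.

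For (ii), let $F$ be a fibre of $\pi$. Then $f-e = n-b-e \ge n-c$, so $H^0(F,\Omega_F^i) = 0$ for $0 < i \le n-c$. The bundle $\Omega^p_X|_F$ has a filtration whose graded pieces are sums of copies of $\Omega^i_F$ with $p-b \le i \le p$. Hence it has no sections when $c < p \le n-c$. The fibres cover a dense subset of $X$, and the assertion follows.
\end{proof}

The binomial coefficient in Proposition \ref{Degree} shows that if $d \le n^k$, and if $n$ is large compared with $k$, then $b \le k$. In the first interesting range one can say more.

\begin{corollary}\label{Quadratic.Range}
Let $X \subseteq \PP^N$ be smooth and non-degenerate, with
\[ n \ge 5c, \qquad 2 \le d < \binom{n-c+1}{2}, \qquad \codim X > c . \]
Then $X$ has a morphism onto a smooth curve, whose general fibre $F$ has degree $\le d/(n-c+1)$. If moreover $d \le \frac{1}{c}\binom{n-c+1}{2}$, then $F$ is a complete intersection.
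\end{corollary}

\begin{proof}
By Theorem \ref{ThmA}, the hypothesis on the codimension rules out $b = 0$, and the hypothesis on the degree rules out $2 \le b \le c$. So $\pi$ defines a rational map to a smooth projective curve. A point of indeterminacy would lie on the closure of every fibre, so this map is a morphism. The bound on $\deg F$ is Proposition \ref{Degree}.

For the last statement we may assume that $e \ge 1$. By \cite{BEL}, a smooth variety of codimension $e$ in $\PP^r$ that is cut out scheme-theoretically by forms of degree $\le r/(2e)$ is a complete intersection. Now $F$ is cut out by forms of degree $\deg F$, and
\[ \deg F \ \le \ \frac{n-c}{2c} \ \le \ \frac{f+e}{2e}. \qedhere \]
\end{proof}

\begin{example}\textbf{(The boundary of Theorem \ref{ThmB}).}
The Grassmannian of lines in $\PP^4$ has dimension $6$, degree $5$ and codimension $3$. The spinor variety in $\PP^{15}$ has dimension $10$, degree $12$ and codimension $5$. Both have Picard number one, and in both cases $n = 4c-2$ and $\codim X > \log_2 d$. So the hypothesis $n \ge 4c$ cannot be relaxed to $n \ge 4c-2$. \qed
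\end{example}

\section{Singular Varieties and Arbitrary Ground Fields}

This section is devoted to Theorem \ref{ThmD}. On a singular variety the proof of Lemma \ref{Transitive} breaks down, and over a non-closed field the components of a tangent section may be permuted by the Galois group. We therefore work instead with the second fundamental form.

Let $\beta : T \times T \lra W$ be a bilinear map of finite-dimensional vector spaces over a field $k$. Its \emph{geometric rank} is the codimension, over $\overline{k}$, of the set of pairs $(u,v)$ with $\beta(u,v) = 0$. Its \emph{slice rank} is the least value of
\[ \codim U_1 + \codim U_2 + \dim M, \]
taken over all $k$-subspaces $U_1,U_2 \subseteq T$ and $M \subseteq W$ with $\beta(U_1,U_2) \subseteq M$. The following theorem builds on Derksen's work \cite{Derksen} on the behavior of slice rank under field extensions.

\begin{theorem}[Cohen--Moshkovitz \cite{CM}]\label{CM.Thm}
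Over a perfect field, the slice rank is at most three times the geometric rank.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{ThmD}]
Let $n = \dim X$. If $n \le 6c$ we take $\phi$ to be the identity, so assume that $n > 6c$. Let $x$ be the generic point of $X$, and let
\[ \beta : T \times T \lra W \]
be the second fundamental form at $x$. Here $T$ and $W$ are the tangent and normal spaces, which are vector spaces over $k = K(X)$. Elements $\nu \in W^*$ correspond to linear forms vanishing on $\TT_xX$, and $\nu \circ \beta$ is the Hessian at $x$ of the restriction of such a form to $X$.

The cone $\{ u \mid \beta(u,u) = 0\}$ contains the tangent cone of $X \cap \TT_xX$ at $x$. By Lemma \ref{Tangent.Lemma}, whose proof is valid over $\overline{k}$, it has a component $Q$ of dimension $\ge n-c$. If $u$ is a smooth point of $Q$ and $v$ is tangent to $Q$ at $u$, then $\beta(u,v) = 0$. So $\beta$ has geometric rank $\le 2c$. Theorem \ref{CM.Thm} then provides $k$-subspaces $U_1, U_2, M$ as above such that, with
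\[ r = \codim U_1 + \codim U_2, \qquad m = \dim M, \]
we have $r+m \le 6c$. For every $\nu \in M^\perp$ the form $\nu\circ\beta$ vanishes on $U_1 \times U_2$, and hence has rank $\le r$. If $M = W$, then $X$ has codimension $m \le 6c$ and we take $B$ to be a point. So assume that $M^\perp \ne 0$.

Over a smooth dense open set $U \subseteq X$, consider the conormal variety
\[ C \ = \ \big\{ (x,H) \in U \times \PP^{N*} \ \big| \ \TT_xX \subseteq H \big\}, \]
which is smooth of dimension $N-1$. After shrinking $U$, the subspace $M^\perp$ spreads out to a projective subbundle $S \subseteq C$ of codimension $m$, defined over $K$, at each point of which the Hessian has rank $\le r$. Let
\[ \psi : S \lra Y \subseteq \PP^{N*} \]
be the second projection, $Y$ being the closure of its image.

Recall that the kernel of the differential of $C \lra \PP^{N*}$ at $(x,H)$ is isomorphic to the kernel of the Hessian of $H$ at $x$. So $d\psi$ has everywhere a kernel of dimension $\ge n-r-m$. By generic smoothness there is a smooth dense open set $Y^0 \subseteq Y$ over which $\psi$ is smooth, of relative dimension
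\[ f \ \ge \ n-r-m . \]
Note that $\dim Y = N-1-m-f$.

Now let $H \in Y^0$ and $(x,H) \in S$. Differentiate the incidence relation $x \in H$ along $S$. Since $H$ is tangent to $X$ at $x$, and since $\psi$ is a submersion at $(x,H)$, one finds that $\TT_HY$ lies in the hyperplane of $\PP^{N*}$ dual to $x$. Thus the whole fibre $\psi^{-1}(H)$, viewed as a subset of $U$, lies in the linear space dual to $\TT_HY$. That space has dimension
\[ N-1-\dim Y \ = \ f+m . \]

It remains to select one of these fibres through a general point. Consider linear subspaces $\Pi \subseteq \PP^{N*}$ whose codimension equals the dimension of the fibres $S_x$ of $S \lra U$. The condition that $\Pi$ meet $S_x$ in a single point, and that this point lie in $Y^0$, is open and non-empty on pairs $(x,\Pi)$. As $K$ is infinite, there is a subspace $\Pi$ defined over $K$ for which the condition holds on a dense open set $U' \subseteq U$. Define
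\[ \phi : U' \lra Y^0, \qquad \phi(x) = S_x \cap \Pi, \]
and let $B$ be the closure of the image. For $H \in \phi(U')$ one has $\phi^{-1}(H) = U' \cap \psi^{-1}(H)$. So the fibres of $\phi$ have dimension $f$, and codimension $\le m \le 6c$ in their spans. Finally $\dim B = n-f \le r+m \le 6c$.
\end{proof}

\begin{example}\textbf{(The logarithm is necessary).}
Let $X$ be a cone, of any dimension, over the quadratic Veronese embedding of $\PP^c$. It has degree $2^c$. A subvariety $Z \subseteq X$ of codimension $b$ through a general point projects onto a subvariety of $\PP^c$ of dimension $j \ge c-b$. The Veronese image of the latter has codimension $\ge \binom{j+1}{2} \ge j$ in its span, and hence so does $Z$. Therefore the codimensions of $Z$ in $X$ and in $\spn{Z}$ add up to at least $c$. Thus Theorem \ref{ThmD} is optimal up to the constant $6$. \qed
\end{example}

\section{Open Problems}

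We close with three questions. The first concerns the boundary of the fibration.

\begin{problem}
In the situation of Theorem \ref{ThmA}, does $\pi$ extend to a flat morphism from $X$ onto a smooth projective variety?
\end{problem}

\noindent The equivalence relation of \S 2 is closed on all of $X$, so the first thing to decide is whether a special class can have larger dimension than the general one.

Next, one would like to know the correct exponent.

\begin{problem}
Let $d(n)$ be the least degree of a smooth non-degenerate $n$-fold of Picard number one and codimension $\ge n$. Is it true that $d(n)^{1/n} \to 2$?
\end{problem}

\noindent Theorem \ref{ThmB} and the Veronese embedding give $2^{n/4} < d(n) \le 2^n$.

Finally, the theorems of \cite{GL} and \cite{LazBarth} apply to any branched covering of $\PP^n$, whereas our arguments use an embedding in an essential way.

\begin{problem}
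Let $X \lra \PP^n$ be a finite morphism of degree $d$, with $X$ smooth of Picard number one. Does $X$ have the rational cohomology of $\PP^n$ in degrees $\le n - C\log d$, for an absolute constant $C$?
\end{problem}

\end{document}
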